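\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\title{Bounded left Engel elements in right-orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a right-orderable group. We prove that any $m$ left $n$-Engel elements of $G$ generate a nilpotent subgroup whose class is bounded in terms of $m$ and $n$. Consequently the bounded left Engel elements of $G$ form a subgroup of its Hirsch-Plotkin radical. This answers the questions on right-ordered and on linearly ordered groups in Problem 16.15 of the Kourovka Notebook.
\end{abstract}

\section{Introduction}

For elements $g,a$ of a group $G$ write $[g,a]=g^{-1}g^a$ and $[g,{}_{n+1}a]=[[g,{}_na],a]$. We call $a$ a {\it left $n$-Engel element} if $[g,{}_na]=1$ for every $g\in G$, and a {\it bounded left Engel element} if this holds for some $n\geq1$. When $G$ satisfies the maximal condition, these elements make up the Hirsch-Plotkin radical $HP(G)$, by a theorem of Baer [1]. Plotkin asked whether they form a subgroup in every group, and Sozutov [17] showed that they do not. In Problem 16.15 of the Kourovka Notebook [10], Bludov asks the same question for torsion-free groups, for right-ordered groups and for linearly ordered groups (see also [3]). We give a positive answer for the last two classes. Recall that a group is {\it right-orderable} if it has a total order invariant under right multiplication, and {\it orderable} if it has one invariant on both sides.

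Earlier results on ordered groups require many elements to be Engel. Kim and Rhemtulla [11] proved that orderable $n$-Engel groups are nilpotent, and Longobardi and Maj [13] proved this for right-orderable $4$-Engel groups. The closest work is that of Shumyatsky, Tortora and Tota [16]. They show that if $v$ is a multilinear commutator word and all values of a fixed power of $v$ are left $n$-Engel in an orderable group $G$, then $v(G)$ is locally nilpotent. In our problem nothing is known in advance about products or commutators of the given elements, and the order is invariant on one side only.

Our use of sandwiches is suggested by the work of Tracey and Traustason [18] on left $3$-Engel elements (see also [9,19]). They study an Engel element through the groups generated by finitely many of its conjugates. For $n=3$ these are sandwich groups, the analogues of the sandwich algebras of Kostrikin and Zelmanov. They settle configurations of small rank first, and they remove a generator by replacing the others with their conjugates under it. For general $n$ the conjugates are not sandwiches, but we will see that they force sandwiches to appear in certain Lie algebras, and this controls the nilpotent quotients. Removing generators one at a time then leaves a finitely generated normal subgroup with finite abelianisation. We deal with that subgroup through its actions on the line.

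\head{Definition.} An automorphism $a$ of a group $N$ is {\it $n$-unipotent} if $[g,{}_na]=1$ for all $g\in N$. When $a$ is given, we write $g_k=g^{a^k}$. Throughout the paper $q=2^n$.

\begin{lemm}
There are integers $k_1,\ldots,k_q\in\{0,\ldots,n\}$, depending only on $n$, such that
$$[g,{}_na]=g_{k_q}^{\epsilon_q}\cdots g_{k_1}^{\epsilon_1},\qquad \epsilon_j=(-1)^{n-k_j},\qquad |k_{j+1}-k_j|=1.$$
Each of $0$ and $n$ occurs exactly once among the $k_j$.
\end{lemm}
{\bf Proof}\ \ For $n=1$ the word is $g_0^{-1}g_1$. If $w$ is the word for $n$, then $w^{-1}w^a$ is the word for $n+1$. Where its two halves meet, the indices are $k_q$ and $k_q+1$. All the claims follow by induction. $\Box$

\head{Removing generators.} If $[g,{}_na]=1$, then Lemma 1.1 expresses $g_n$ in terms of $g_0,\ldots,g_{n-1}$ and $g_0$ in terms of $g_1,\ldots,g_n$. Hence $\langle g\rangle^{\langle a\rangle}=\langle g_0,\ldots,g_{n-1}\rangle$. We combine this familiar fact, which is used in a similar way in [16], with a normaliser argument going back to Baer and Plotkin.

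\begin{lemm}
Let $H$ be generated by finitely many left $n$-Engel elements. If $N\unlhd H$ and $H/N$ is nilpotent, then $N$ is finitely generated.
\end{lemm}
{\bf Proof}\ \ Let $E$ be the set of conjugates of the generators. We construct a chain $N=H_0\unlhd H_1\unlhd\cdots\unlhd H_r=H$ with $H_{i+1}=H_i\langle e_i\rangle$ and $e_i\in E$. Suppose that $H_i=\langle N,H_i\cap E\rangle$ is a proper subgroup. Take a subnormal series $H_i=K_0\unlhd K_1\unlhd\cdots\unlhd H$, and let $j$ be least such that $K_j\cap E$ has an element $e_i\notin H_i$. Then $e_i$ normalises $K_{j-1}\cap E=H_i\cap E$, and hence normalises $H_i$. The construction ends because $H/N$ satisfies the maximal condition.

Suppose that $H_{i+1}$ is finitely generated. Then $H_{i+1}=\langle F,e_i\rangle$ for a finite set $F\subseteq H_i$. The subgroup $\langle F\rangle^{\langle e_i\rangle}$ of $H_i$ is finitely generated, and it is normal in $H_{i+1}$ with cyclic quotient. Thus $H_i$ is finitely generated, and the lemma follows by downward induction. $\Box$

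\head{Reduction to two statements.} For positive integers $m$ and $n$, consider the following assertions.
\begin{description}
\item[$\mathcal N(m,n)$:] There is an integer $c=c(m,n)$ such that every torsion-free nilpotent group generated by $m$ left $n$-Engel elements has class at most $c$.
\item[$\mathcal U(n)$:] Let $N\neq1$ be a finitely generated right-orderable group with $N/N'$ finite. Then $N$ has a normal subgroup $K$ of infinite index that contains $[N,a]$ for every $n$-unipotent automorphism $a$ of $N$.
\end{description}

\begin{prop}
Suppose that $\mathcal N(m,n)$ and $\mathcal U(n)$ hold. Then every right-orderable group $H$ generated by $m$ left $n$-Engel elements is nilpotent of class at most $c=c(m,n)$.
\end{prop}
{\bf Proof}\ \ By Lemma 1.2, $N=\gamma_{c+1}(H)$ is finitely generated. So $H/N'$ is polycyclic, and by Baer's theorem it is nilpotent. Its torsion subgroup is finite and, by $\mathcal N(m,n)$, contains $N/N'$. Suppose that $N\neq1$, and let $K$ be given by $\mathcal U(n)$. Every generator of $H$ normalises $K$ and centralises $N/K$. Hence $N/K$ is abelian and therefore finite, a contradiction. $\Box$

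\medskip
We can now state our result.

\begin{theo}
Let $G$ be a right-orderable group. Any $m$ left $n$-Engel elements of $G$ generate a nilpotent subgroup of class at most $c(m,n)$, a number depending only on $m$ and $n$. The bounded left Engel elements of $G$ form a characteristic subgroup of $G$ contained in $HP(G)$.
\end{theo}

\head{Remarks.} (1) The second assertion follows from the first. Let $a,b$ be left $n$-Engel and put $z=ab^{-1}$. For any $g\in G$, both $z$ and $[g,z]$ lie in $\langle a,b,a^g,b^g\rangle$. Thus $z$ is left $(c(4,n)+1)$-Engel.

(2) By Heineken's identity $[g,{}_{n+1}a]=[(a^{-1})^g,{}_na]^a$, the inverse of a bounded right Engel element is a bounded left Engel element. So in a right-orderable group every bounded right Engel element is itself a bounded left Engel element.

(3) We obtain no explicit value for $c(m,n)$. We also do not address arbitrary torsion-free groups or unbounded Engel elements.

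\medskip
It remains to prove $\mathcal N(m,n)$ and $\mathcal U(n)$. Section 2 contains the work on sandwiches needed for the first statement, and Section 3 the work on group actions needed for the second. Both proofs are completed in Section 4.

\section{Sandwiches and Lie algebras of rank $2$}

All algebras in this section are over $\Q$. The terms of the lower central series of a Lie algebra $L$ are denoted by $L^i$. For an element $y$ we use the capital letter $Y$ for the operator $z\mapsto[z,y]$, written on the right. An element $s$ is a {\it sandwich} if $S^2=0$ and a {\it Jordan element} if $S^3=0$. A Lie algebra is {\it nondegenerate} if it has no non-zero sandwiches. A Jordan algebra is {\it nondegenerate} if its quadratic operators satisfy $U_y\neq0$ for $y\neq0$. We need the following known results.
\begin{description}
\item[(F1)] A Lie algebra generated by finitely many sandwiches is nilpotent [22].
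\item[(F2)] If $X^k=0$ with $k\geq4$, and $z=yX^{k-1}$, then $Z^{k-1}=0$ [12, Lemma 2.1.1]. So an ideal containing a non-zero ad-nilpotent element of $L$ contains a non-zero Jordan element of $L$.
\item[(F3)] If $s$ is a Jordan element and $y\in L$, then $S^2YS^2=0$, and $r=yS^2$ is a Jordan element with $R^2=S^2Y^2S^2$ [2,7].
\item[(F4)] If $s$ is a Jordan element, then $L_s=L/\ker S^2$ is a Jordan algebra in which $U_y$ is induced by $S^2Y^2$, up to a non-zero constant. It is nondegenerate if $L$ is [7].
\item[(F5)] A nondegenerate Jordan algebra that is nil of bounded index is zero [20]; see also [21, Section 2].
\end{description}

Suppose that $L$ is generated by ad-nilpotent elements $x_1,\ldots,x_m$. Let $\Gamma$ be the group generated by the automorphisms $\exp(tX_i)$, $t\in\Q$. A $\Gamma$-invariant subspace is invariant under each $X_i$, and so is an ideal. In particular $L$ is spanned by the ad-nilpotent elements $x_i^\gamma$, $\gamma\in\Gamma$, and the sandwiches of $L$ span an ideal. The next lemma is a version of an argument in [21, Section 2].

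\begin{lemm}
Let $L$ be residually nilpotent but not nilpotent, and generated by finitely many ad-nilpotent elements. Then $L$ has a nondegenerate quotient that is residually nilpotent but not nilpotent.
\end{lemm}
{\bf Proof}\ \ Call an ideal $I$ {\it small} if $L^c\not\subseteq I+L^{c+1}$ for all $c$. The zero ideal is small. As each $L^c/L^{c+1}$ has finite dimension, Zorn's lemma gives a maximal small ideal $I$. The ideal $\bigcap_c(I+L^c)$ is also small, so $L/I$ is residually nilpotent. It is not nilpotent, and we may assume that $I=0$.

Suppose that the ideal $K$ spanned by the sandwiches is non-zero. Then there is $c$ such that $P=L^c$ lies in $K+L^{c+1}$, and hence in $K+L^d$ for every $d$. The space $P/[P,P]$ is a finitely generated module for $L/P$, and $L/P$ has a finite basis of elements acting nilpotently on it. By the Poincar\'e-Birkhoff-Witt theorem it has finite dimension. Thus there is $d\geq c$ with $L^d\subseteq[P,P]+L^e$ for all $e$.

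Choose finitely many elements of $K\cap P$ that span $P$ modulo $L^d$. By (F1) they generate a finite-dimensional subalgebra $K_0$. For $e\geq c$ we have $P=K_0+[P,P]+L^e$. Since $P/L^e$ is nilpotent, this gives $P=K_0+L^e$. So $\dim L/L^e$ is bounded, although the zero ideal is small. This contradiction shows that $K=0$. $\Box$

\begin{lemm}
Let $s$ be a Jordan element of a nondegenerate Lie algebra $L$, and let $I$ be an ideal containing $LS^2$. Suppose that, for some $k$, the ideal $I$ is spanned by elements $x$ satisfying
$$r(X^2R^2)^k=0\quad\mbox{for all }r\in LS^2.$$
Then $s=0$.
\end{lemm}
{\bf Proof}\ \ Let $x$ be one of the spanning elements and put $J=L_s$. The local algebra $J_x$ is the $x$-homotope of $J$ modulo its ideal $\ker U_x$. It is a Jordan algebra whose quadratic operators are induced by the maps $U_xU_y$. It is nondegenerate, since $U_xU_yU_x=U_{yU_x}$ vanishes only when $yU_x=0$.

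The $(2k+1)$-th power of $y$ in the homotope is $y(U_xU_y)^k$. This is zero in $J$, because for $r=yS^2$ we have
$$y(S^2X^2S^2Y^2)^kS^2=r(X^2R^2)^k=0.$$
By (F5), $J_x=0$. Hence $U_x=0$, and so $xS^2=0$.

We have shown that $IS^2=0$. For any $y\in L$ it follows that $LS^2Y^2S^2\subseteq IS^2=0$. By (F3), $yS^2$ is a sandwich and is therefore zero. Then $s$ is a sandwich, and $s=0$. $\Box$

\head{Definition.} We call $x\in L$ an {\it $E_n$-element} if $X^n=0$ and, for each $y\in L$,
$$[\exp(tY),{}_n\exp X]=1$$
in the group of units of ${\rm End}(L)[[t]]$. This property is preserved under passing to subalgebras, quotients and Cartesian products.

\begin{lemm}
There are signs $\eta_1,\ldots,\eta_{q-1}$, depending only on $n$, such that every $E_n$-element $x$ and every Jordan element $r$ satisfy
\begin{equation}
R^2e^{\eta_1X}R^2e^{\eta_2X}\cdots R^2e^{\eta_{q-1}X}R^2=0.
\end{equation}
\end{lemm}
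{\bf Proof}\ \ Put $a=e^X$ and $g=e^{tR}$, so that $g^{\pm1}=1\pm tR+t^2R^2/2$. By Lemma 1.1 the word $[g,{}_na]$ contains $q$ factors $g^{\pm1}$, and neighbouring ones are separated by $a^{\pm1}$. Take the coefficient of $t^{2q}$. (This device is familiar from the study of identities with constants in linear groups [8].) $\Box$

\begin{prop}
There is an integer $c_0=c_0(n)$ such that every residually nilpotent Lie algebra $L$ generated by an $E_n$-element $x$ and a Jordan element $s$ is nilpotent of class at most $c_0$.
\end{prop}
{\bf Proof}\ \ If there were no such bound, then a subalgebra of a Cartesian product would give an example $L$ that is not nilpotent. Let $\tilde L$ be the $\Q[\tau]$-subalgebra of $L\otimes\Q[\tau,\tau^{-1}]$ generated by $\tilde x=\tau^{-1}x$ and $\tilde s=\tau^{-1}s$. Then
$$\tilde L/\tau\tilde L\cong\bigoplus_{i\geq1}L^i/L^{i+1}.$$
By Lemma 2.1 this graded algebra has a nondegenerate quotient $Q$ that is not nilpotent.

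Let $r$ be any Jordan element of $\tilde L$. Substituting a non-zero rational number for $\tau$ turns $r$ into a Jordan element of $L$. Hence (1) holds for $r$ as an identity of operators on $\tilde L$, with $X=\tau\tilde X$. As $R^4=R^2XR^2=0$, each factor $e^{\eta X}$ in (1) can be replaced by
$$e^{\eta X}-1-\eta X=\tfrac12\tau^2\tilde X^2+\tfrac16\eta\tau^3\tilde X^3+\cdots.$$
Dividing by $\tau^{2(q-1)}$, we see that $(R^2\tilde X^2)^{q-1}R^2$ maps $\tilde L$ into $\tau\tilde L$. In particular
\begin{equation}
r(\tilde X^2R^2)^q\in\tau\tilde L.
\end{equation}

Let $\Gamma$ be generated by the automorphisms $\exp(t\tilde X)$ and $\exp(t\tilde S)$ of $\tilde L$, for $t\in\Q$. It permutes the Jordan elements, so (2) also holds with $\tilde x^\gamma$ in place of $\tilde x$ for each $\gamma\in\Gamma$. The images of the $\tilde x^\gamma$ span an ideal $I$ of $Q$, and $Q^2\subseteq I$ because $Q/I$ has one generator. By (F3) we can use (2) for all $r\in\tilde L\tilde S^2$. Lemma 2.2 now shows that the image of $\tilde s$ in $Q$ is zero. Then $Q$ is abelian, a contradiction. $\Box$

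\section{Actions on the line and on the circle}

In this section $N\neq1$ is a finitely generated right-orderable group with $N/N'$ finite, and $A$ is a finite symmetric generating set containing $1$. Actions on $\R$ and $S^1$ are by orientation-preserving homeomorphisms, written on the left. An action is {\it minimal} if all its orbits are dense. An action on $\R$ or $S^1$ is {\it proximal} if every compact interval (proper closed arc) can be mapped into every non-empty open interval (arc). A non-trivial action $\sigma$ on $\R$ is {\it $A$-harmonic} if
$$\frac1{|A|}\sum_{s\in A}\sigma(s)x=x\quad\mbox{for all }x\in\R.$$
We use three known facts.
\begin{description}
\item[(F6)] $N$ has a minimal action on $\R$. Indeed, being countable and right-orderable, it acts on $\R$ without a global fixed point. No orbit is closed and discrete, since $N$ does not map onto $\mathbb Z$. So there is a perfect minimal set [6, Proposition 6.1], and one collapses its gaps.
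\item[(F7)] Every minimal action of $N$ on $\R$ is conjugate, by an increasing homeomorphism, to an $A$-harmonic action [6].
\item[(F8)] A minimal action on $\R$ is conjugate to an action by translations, or is conjugate to a lift of a proximal action on $S^1$, or is proximal [14]; see also [4, Section 2]. The first case cannot occur for $N$.
\end{description}

\subsection{Harmonic actions}

For an action $\sigma$ on $\R$ and $y\in\R$, define $\sigma^y(g)x=\sigma(g)(x+y)-y$. Let $\cX(\sigma)$ be the closure of $\{\sigma^y:y\in\R\}$ under locally uniform convergence. It carries the flow $\tau\mapsto\tau^y$. This construction is due to Deroin [5]. The next lemma is essentially contained in [6].

\begin{lemm}
Let $\sigma$ be $A$-harmonic.

(1) Each $\sigma(g)$ is Lipschitz. There are $b_0,b_1>0$ such that, for all $x$,
$$b_0\leq\max_{s\in A}\,(\sigma(s)x-x)\leq\max_{s\in A}|\sigma(s)x-x|\leq b_1.$$

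(2) $\cX(\sigma)$ is compact and metrisable, and consists of minimal $A$-harmonic actions.
\end{lemm}
{\bf Proof}\ \ (1) The mean length of the images of an interval under the elements of $A$ equals its length. So $\sigma(s)$ is $|A|$-Lipschitz for $s\in A$. For $\phi=\sigma(s)$, the integral $\int_{\phi^{-1}x}^x(\phi y-x)\,dy$ lies between $d^2/(2|A|)$ and $|A|d^2$, where $d=|\phi x-x|$. Its derivative with respect to $x$ is $\phi x+\phi^{-1}x-2x$. The sum of these integrals over $s\in A$ is thus a positive constant. Together with harmonicity this gives the bounds.

(2) Compactness follows from (1), and limits are again harmonic with the same bounds. Call $(x,y)$ a {\it gap} of $\tau\in\cX(\sigma)$ if it misses the $\tau$-orbits of $x$ and $y$. Gaps have length at most $b_1$, images of gaps are gaps, and an action that is not minimal has a gap. If gaps exist, then by compactness some $\tau$ has a gap $(0,\delta)$ of the greatest possible length. By harmonicity all its images have length $\delta$. So the points of the orbit of $0$ are at least $\delta$ apart, and $N$ maps onto $\mathbb Z$, which is impossible. $\Box$

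\begin{lemm}
Let $\rho$ and $\rho'$ be harmonic actions, possibly for different generating sets. If $\rho'=\psi\rho\psi^{-1}$ for an increasing homeomorphism $\psi$, then $\psi$ is uniformly continuous.
\end{lemm}
{\bf Proof}\ \ Say $\rho$ is $A$-harmonic, with constant $b_0$ as above. Let $b$ bound the displacements of the maps $\rho'(s)$, $s\in A$, and fix $\varepsilon>0$. For each $\tau\in\cX(\rho')$, finitely many intervals $\tau(f)(0,\varepsilon)$ cover $[0,b]$. This is an open condition on $\tau$, so one finite set $F$ of elements $f$ serves for all $\tau$.

Suppose that $J=[x,y]$ and $|\psi J|\geq\varepsilon$. The intervals $\rho'(f)\psi J$, $f\in F$, cover $[\psi x,\psi x+b]$. Hence the intervals $\rho(f)J$ cover $[x,\max_{s\in A}\rho(s)x]$, which has length at least $b_0$. As the maps $\rho(f)$ are Lipschitz, $|J|$ has a positive lower bound depending only on $\varepsilon$. $\Box$

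\medskip
Take an $A$-harmonic action $\sigma_0$ and a minimal non-empty closed flow-invariant subset of $\cX(\sigma_0)$. Applying (F8) to its members, we find that one of the following holds.
\begin{description}
\item[Circle case.] $N$ has a proximal action $\sigma$ on $S^1$. We put $\cX=S^1$.
\item[Line case.] There is a compact set $\cX$ of proximal $A$-harmonic actions on which the flow is minimal. We fix $\sigma\in\cX$.
\end{description}
In the line case $N$ acts on $\cX$ by $u\cdot\tau=\tau^{\tau(u)0}$, so that $u\cdot\tau^y=\tau^{\tau(u)y}$. In both cases $N$ acts minimally on $\cX$.

\head{Hypothesis.} For the rest of this section $a$ is an $n$-unipotent automorphism of $N$ with $[N,a]\not\leq\ker\sigma$.

\subsection{Moving pairs of points apart}

We define a compact metrisable $N$-space $\Omega$ of pairs, on which $u$ moves the first point as $u$ and the second as $u^a$. In the circle case let $\Omega=S^1\times S^1$ and $u(y,z)=(\sigma(u)y,\sigma(u^a)z)$. Let $\Delta$ be the diagonal, and let $\pi_0,\pi_1$ be the two projections.

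In the line case let $\Omega=\cX\times[-\infty,\infty]$ and $\Delta=\cX\times\{0\}$. Write $[\tau,y,z]$ for the point $(\tau^y,z-y)$, and put
$$u[\tau,y,z]=[\tau,\tau(u)y,\tau(u^a)z],\qquad\pi_0[\tau,y,z]=\tau^y,\qquad\pi_1[\tau,y,z]=\tau^z.$$
Since each element of $N$ has bounded displacement, the action extends continuously by $u(\tau,\pm\infty)=(u\cdot\tau,\pm\infty)$. In both cases $\pi_0(u\omega)=u\cdot\pi_0(\omega)$ and $\pi_1(u\omega)=u^a\cdot\pi_1(\omega)$.

\begin{lemm}
No minimal non-empty closed invariant subset $Z$ of $\Omega$ is covered by finitely many translates of $\Delta$.
\end{lemm}
{\bf Proof}\ \ Suppose that $Z$ is so covered. Then $Z\cap\Delta$ has non-empty interior $W$ in $Z$, and the translates of $W$ cover $Z$. In the line case $Z$ has no points at infinity.

We first show that $a$ is induced by a homeomorphism. The maps $\pi_0,\pi_1$ are injective on each translate of $W$. By compactness, the distance between two distinct points of $Z$ with the same image under $\pi_i$ has a positive lower bound. On the other hand, two such pairs have one point in common, and by proximality the interval between their other two points can be contracted. So the pairs can be moved arbitrarily close to each other. It follows that $\pi_0$ and $\pi_1$ are injective on $Z$. By minimality they map $Z$ homeomorphically onto $\cX$. Let $U$ be the open set $\pi_0(W)$.

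In the circle case $Z$ is the graph of a homeomorphism $\alpha$. It fixes $U$ pointwise, and so preserves orientation. In the line case $Z$ is the graph of a continuous function $d:\cX\to\R$ vanishing on $U$, and we put $\alpha y=y+d(\sigma^y)$. Thus $[\sigma,y,\alpha y]\in Z$. The injectivity of $\pi_1$ makes $\alpha$ injective, and as $d$ is bounded, $\alpha$ is an increasing homeomorphism of $\R$. In both cases the invariance of $Z$ gives
\begin{equation}
\alpha\sigma(u)\alpha^{-1}=\sigma(u^a)\quad\mbox{for all }u\in N.
\end{equation}
By the hypothesis, $\alpha\neq1$. Let $I$ be a component of the set of points moved by $\alpha$. In the line case $I$ is bounded, because the flow line of $\sigma$ returns to $U$ in both directions. Let $p$ be the left endpoint of $I$.

Next we find a conjugate $\beta$ of $\alpha$ under $\sigma(N)$ that is the identity near $p$ but not on all of $I$. In the circle case we just map the support of $\alpha$ into a compact subarc of $I$. In the line case the flow is minimal and the set $\{d\neq0\}$ is open and non-empty. So there is $\ell$ such that $\alpha$ fixes no interval of length $\ell$ pointwise. Choose a finite set $F\subseteq N$ with $\cX=\bigcup_{f\in F}f^{-1}\cdot U$. By proximality there is $h\in N$ with $|\sigma(fh)I|>\ell$ for all $f\in F$. Choose $f\in F$ with $\sigma^{\sigma(fh)p}\in U$. Then $\beta=\sigma(fh)^{-1}\alpha\,\sigma(fh)$ is as required.

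Say that a homeomorphism {\it starts at} $z\in I$ if it fixes $(p,z]$ pointwise and moves points arbitrarily close to $z$ on the right. Our $\beta$ starts at some $z\in I$, and then $\alpha\beta\alpha^{-1}$ starts at $\alpha z\neq z$. Hence $\theta(\beta)=\beta^{-1}\alpha\beta\alpha^{-1}$ starts at the earlier of $z$ and $\alpha z$. By induction every $\theta^j(\beta)$ starts at a point of $I$, and so is not the identity. However, (3) shows that $\theta(\beta)\in\sigma(N)$ and that $\theta(\sigma(u))=\sigma([u,a])$. Therefore $\theta^{n+1}(\beta)=1$, a contradiction. $\Box$

\begin{prop}
Let $\omega_1,\ldots,\omega_r\in\Omega$ and let $l_1,\ldots,l_r$ be integers. There is $u\in N$ such that $u_{l_i}\omega_i\notin\Delta$ for all $i$.
\end{prop}
{\bf Proof}\ \ Let $u$ act on $\Omega^r$ as $u_{l_i}$ in the $i$-th coordinate, and let $\Delta_i$ be the closed set on which that coordinate lies in $\Delta$. If the claim fails, the sets $\Delta_i$ cover the orbit closure of $(\omega_1,\ldots,\omega_r)$. Take a minimal subset $Z'$ of this closure. Some $\Delta_i\cap Z'$ has an interior point in $Z'$, so finitely many translates of $\Delta_i$ cover $Z'$. The $i$-th projection of $Z'$ now contradicts Lemma 3.3. $\Box$

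\subsection{Elements that act like step functions}

In this subsection we are in the line case. We look for an element whose first $n+1$ images under $a$, and their inverses, are close to step functions with long steps on a large interval.

\head{Definition.} Let $M$ be a positive integer. A homeomorphism $\phi$ is {\it $M$-sharp at $y$} if there is a point $z$, called its {\it jump}, with the following property: every subinterval $J$ of $[y-M,y+M]$ that misses $[z-1/M,z+1/M]$ satisfies $|\phi J|\leq1/M$. Let $\nu_M(\phi,\Lambda)$ be the least number of unit intervals needed to cover the points of $[-\Lambda,\Lambda]$ at which $\phi$ is not $M$-sharp.

\medskip
We call an action {\it uniformly proximal} if for each $\ell\geq1$ there is a finite set $F\subseteq N$ such that, whenever $J\subseteq I$ are compact intervals with $1/\ell\leq|J|\leq|I|\leq\ell$, some element of $F$ maps $I$ into $J$. Our action $\sigma$ is uniformly proximal. To see this, translate $I$ into $[0,\ell]$. It is then enough to map $[0,\ell]$ into each of finitely many open intervals. This can be done for every $\tau\in\cX$, the condition is open, and $\cX$ is compact.

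Let $s_1,s_2,\ldots$ be independent and uniformly distributed in $A$, and put $w(t)=s_t\cdots s_1$. For an $A$-harmonic action $\rho$ and a bounded interval $J$, the lengths $|\rho(w(t))J|$ form a non-negative martingale. This observation comes from [6].

\begin{lemm}
Let $\rho$ be $A$-harmonic and uniformly proximal. For each $M$ there is a constant $C$ such that, for either sign and all $\Lambda\geq T\geq1$,
$$\sum_{t=1}^T\mathbb E\,\nu_M\bigl(\rho(w(t))^{\pm1},\Lambda\bigr)\leq C\Lambda.$$
\end{lemm}
{\bf Proof}\ \ As $w(t)$ and $w(t)^{-1}$ have the same distribution, it suffices to treat the negative sign. For $r\geq0$, a {\it block of level $r$} is an interval $[2^ri/M,2^r(i+1)/M]$ with $i\in\mathbb Z$. Put $\delta_r=1/(4M(r+1)^2)$. A block $B$ of level $r$ is {\it active at time $t$} if
$$\delta_r\leq|\rho(w(t))B|\leq2M.$$

Suppose that $\rho(w(t))^{-1}$ is not $M$-sharp at $y\in[-\Lambda,\Lambda]$, where $t\leq T$. Then the points $\rho(w(t))(i/M)$, $i\in\mathbb Z$, that lie in $[y-M,y+M]$ form a set of diameter greater than $1/M$. So some interval $[i/M,j/M]$ has an image of length greater than $1/M$ inside $[y-M,y+M]$. This interval is a union of blocks, at most two of each level, and $2\sum_r\delta_r<1/M$. Hence one of these blocks is active.

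The points $y$ arising from one active block can be covered by $2M$ unit intervals. All the blocks concerned lie within distance $\Lambda+M+b_1T$ of $0$. So at most $C_1\Lambda2^{-r}$ of them have level $r$, where $C_1=2M(1+M+b_1)$. It is therefore enough to bound the expected number of times at which a block of level $r$ is active by a polynomial in $r$.

By uniform proximality there is $\lambda$ such that every compact interval $J$ of length $2M$ is mapped into its first third and into its last third by two elements of $A^\lambda$. The $2^j$ products of $j$ factors, each equal to one of these two elements, map $J$ to pairwise disjoint subintervals of $J$. One of them thus maps $J$ to an interval of length at most $2M2^{-j}$. Let $j$ be least with $2M2^{-j}\leq\delta_r/2$, so that $j=O(\log(r+2))$.

Suppose that $B$ is active at some time. With conditional probability at least $|A|^{-\lambda j}$, the next $\lambda j$ steps reduce the length of its image to at most $\delta_r/2$. After that, by the maximal inequality for non-negative martingales, $B$ is never active again with conditional probability at least $1/2$. The expected number of active times is therefore at most $2\lambda j|A|^{\lambda j}$, which is bounded by a polynomial in $r$. $\Box$

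\begin{prop}
For each $M$ there are $h\in N$, $x\in\R$ and $D\geq M$ such that each of the maps $\sigma(h_k)^{\pm1}$, $0\leq k\leq n$, moves every point by at most $D$ and is $M$-sharp at every point of $[x-MD,x+MD]$.
\end{prop}
{\bf Proof}\ \ The action $\sigma_k(g)=\sigma(g_k)$ is uniformly proximal, and it is harmonic for the generating set $A^{a^{-k}}$. By (F7) it has an $A$-harmonic conjugate $\rho=\psi\sigma_k\psi^{-1}$. By Lemma 3.2 both $\psi$ and $\psi^{-1}$ are uniformly continuous. In particular they grow at most linearly and map intervals of bounded length to intervals of bounded length. Hence $\rho$ is uniformly proximal. Also, for $M'$ large enough, $M'$-sharpness of $\rho(g)$ at $\psi y$ implies $M$-sharpness of $\sigma_k(g)$ at $y$. So there is $C'\geq1$ with
$$\nu_M(\sigma_k(g),\Lambda)\leq C'\nu_{M'}(\rho(g),C'\Lambda)\quad\mbox{for all }g\in N,\ \Lambda\geq1.$$

Let $\nu(t)$ be the sum of the numbers $\nu_M(\sigma_k(w(t))^{\pm1},\Lambda)$ over $0\leq k\leq n$ and both signs. By Lemma 3.5 there is a constant $C$ with $\sum_{t\leq T}\mathbb E\,\nu(t)\leq C\Lambda$ whenever $\Lambda\geq T$. Let $b\geq M$ bound the displacements of all the $\sigma_k(s)$, $s\in A$. Choose $T$ with $\sum_{t\leq T}1/t>4MbC$, and put $\Lambda=2MbT$. Then for some $t\leq T$ and some value $h$ of $w(t)$ we have
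$$\nu(t)<\frac{\Lambda}{4MD},\qquad\mbox{where }D=bt.$$
The points within distance $MD$ of the corresponding $\nu(t)$ unit intervals form a set of measure at most $3MD\,\nu(t)<\Lambda$. Choose $x\in[-\Lambda/2,\Lambda/2]$ outside this set. As $MD\leq\Lambda/2$, it has the required property. $\Box$

\section{Proof of the main result}

By Proposition 1.3, the two proofs below establish Theorem 1.4.

\subsection{Proof of $\mathcal N(m,n)$}

Let $H$ be a torsion-free nilpotent group generated by left $n$-Engel elements $a_1,\ldots,a_m$. Its Mal'cev Lie algebra $L$ is generated by the elements $x_i=\log a_i$ and has the same class as $H$. The map $y\mapsto\log[\exp y,{}_na_i]$ is polynomial. It vanishes on the Zariski dense set $\log H$, and so on all of $L$. Its linear part is $(e^{X_i}-1)^n$, whence $X_i^n=0$. Applying the adjoint representation, we see that each $x_i$ is an $E_n$-element.

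Suppose that the classes of such groups $H$ are unbounded. Inside the Cartesian product of their Lie algebras we find a residually nilpotent, non-nilpotent Lie algebra generated by $m$ $E_n$-elements. By Lemma 2.1 there is a nondegenerate algebra $Q$ with the same properties.

Let $x\neq0$ be one of its generators, and let $I$ be the ideal spanned by the conjugates $x^\gamma$, $\gamma\in\Gamma$. By (F2), $I$ contains a Jordan element $s\neq0$, and clearly $QS^2\subseteq I$. Let $z=x^\gamma$ and $r\in QS^2$. Then $z$ is an $E_n$-element and $r$ is a Jordan element. By Proposition 2.4 they generate a subalgebra of class at most $c_0$, so $r(Z^2R^2)^{c_0}=0$. Lemma 2.2 gives $s=0$, a contradiction. $\Box$

\subsection{Proof of $\mathcal U(n)$}

Let $\sigma$ be the action chosen in Section 3.1, and put $K=\ker\sigma$. This subgroup has infinite index, since $\sigma$ is minimal. Suppose that $[N,a]\not\leq K$ for some $n$-unipotent automorphism $a$, so that the results of Section 3 apply.

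For $h,u\in N$, use the notation of Lemma 1.1 to define
$$\phi_j=\sigma(h_{k_j})^{\epsilon_j},\qquad\kappa_j=\sigma(u_{k_{j+1}}^{-1}u_{k_j}).$$
The relation $[uhu^{-1},{}_na]=1$ gives
\begin{equation}
\phi_q\kappa_{q-1}\phi_{q-1}\cdots\kappa_1\phi_1=\sigma(u_{k_q}^{-1}u_{k_1}).
\end{equation}
The right side does not depend on $h$. We will find a sequence of elements $h$ and one element $u$ for which the left side collapses an interval.

\head{The circle case.} Here we use ping-pong, in the manner of Margulis [15]. By proximality, the orbit closure of any probability measure on $S^1$ contains a point mass. Let $g\in N$ act on $(n+1)$-tuples of probability measures through $\sigma(g_0),\ldots,\sigma(g_n)$. Treating one coordinate at a time, we find a tuple of point masses in the orbit closure of the tuple of Lebesgue measures. So along some sequence of elements $h$, each $\sigma(h_k)$ pushes Lebesgue measure towards a point mass, say at $y$. After passing to a subsequence, $\sigma(h_k)^{-1}$ converges to a constant $z$ locally uniformly off $y$, and $\sigma(h_k)$ converges to $y$ locally uniformly off $z$.

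Thus each $\phi_j$ converges to a constant $y_j$ locally uniformly off a point $z_j$. Since $k_{j+1}=k_j\pm1$, Proposition 3.4 gives $u\in N$ with
$$\sigma(u_{k_j})y_j\neq\sigma(u_{k_{j+1}})z_{j+1}\qquad(1\leq j<q).$$
This says that $\kappa_jy_j\neq z_{j+1}$. The left side of (4) therefore converges to the constant $y_q$ off $z_1$, a contradiction.

\head{The line case.} For each $M\geq2q$ take $h,x,D$ from Proposition 3.6. We define indexed families $P_0,\ldots,P_q$ of points, where $P_j$ has $2^j$ members, all within distance $2jD$ of $x$. Let $P_0=\{x\}$. Suppose that $y\in P_j$ with $j<q$. As $|y-x|\leq MD$, the map $\phi_{j+1}$ is $M$-sharp at $y$. Let $z(y)$ be a jump for it, and put into $P_{j+1}$ the two points
$$y^-=\phi_{j+1}(y-M),\qquad y^+=\phi_{j+1}(y+M).$$
The definition of sharpness gives the following.
\begin{itemize}
\item[($*$)] If an interval $J\subseteq[y-M,y+M]$ has distance greater than $1/M$ from $z(y)$, then $\phi_{j+1}J$ has length at most $1/M$ and lies within $1/M$ of $y^-$ or of $y^+$.
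\end{itemize}

All these points depend on $M$, but their number does not. Pass to a subsequence along which $[\sigma,y,z(y)]$ and $[\sigma,z(y),y]$ converge in $\Omega$, for each $y\in P_j$ and $1\leq j<q$. If $k_{j+1}=k_j+1$, take the first limit with the integer $k_j$. Otherwise take the second limit with the integer $k_{j+1}$. Applying Proposition 3.4 to this finite collection, we get $u\in N$ such that all the numbers
$$|\sigma(u_{k_j})y-\sigma(u_{k_{j+1}})z(y)|$$
stay bounded away from $0$ as $M\to\infty$. The maps $\sigma(u_k)$ are Lipschitz, so there is $\varepsilon>0$ such that, for large $M$,
\begin{equation}
|\kappa_jy-z(y)|\geq\varepsilon\qquad(y\in P_j,\ 1\leq j<q).
\end{equation}

One of $[x-2,x-1]$ and $[x+1,x+2]$ has distance greater than $1/M$ from $z(x)$. Call it $J$, and put $J_j=\phi_j\kappa_{j-1}\cdots\kappa_1\phi_1J$. We claim that, for large $M$, the interval $J_j$ has length at most $1/M$ and lies within $1/M$ of a point $y\in P_j$.

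For $j=1$ this is ($*$). Assume it for some $j<q$. The map $\kappa_j$ is Lipschitz, has bounded displacement and does not depend on $M$. So, for large $M$, the interval $\kappa_jJ_j$ lies in $[y-M,y+M]$, and by (5) its distance from $z(y)$ is at least $\varepsilon/2>1/M$. Now ($*$) gives the claim for $j+1$.

The left side of (4) thus maps the unit interval $J$ to an interval of length at most $1/M$. The right side is a fixed map with a Lipschitz inverse, so this is impossible for large $M$. This proves $\mathcal U(n)$, and with it Theorem 1.4. $\Box$

\end{document}
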